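\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\apx}{\tilde\Lambda}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Approximation by Closed Special Legendrian Submanifolds of $\Sph^{2n+1}$\\ and the Topology of Special Lagrangian Singularities}
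\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge3$. We prove that every compact piece of a special Legendrian submanifold of $\Sph^{2n+1}$ is a smooth limit of pieces of closed immersed special Legendrian submanifolds. We also determine which compact $n$-manifolds with boundary occur as domains in the link of an isolated special Lagrangian singularity in $\C^{n+1}$, whose tangent cone is allowed to be immersed. They are exactly the orientable ones with trivial complexified tangent bundle. In particular, every closed orientable manifold of dimension three or four is a connected summand of such a link. The proof corrects an arbitrary closed Legendrian with small angle function by tying it, through a dense array of small necks, to rigid networks of equatorial $n$-spheres.
\end{abstract}

\tableofcontents

\section{Introduction and Statement of Results}

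\subsection{Background}

\paragraph{Singularities and their links.}
Special Lagrangian submanifolds are calibrated, and so they minimize volume \cite{HL}. Their singularities are a central difficulty in the study of their moduli spaces \cite{Joyce} and in the variational approach of Schoen and Wolfson \cite{SW}. The basic model for a singularity in $\C^{n+1}$ is the cone over a closed special Legendrian submanifold of $\Sph^{2n+1}$. Up to a Hopf rotation, these are the closed minimal Legendrian submanifolds. The special Legendrian equation has an infinite-dimensional space of local solutions, but closed solutions are hard to find. This raises two questions. How much does closing up restrict the local geometry of a solution? And what topology can the link of a singularity have?

\paragraph{Known examples.}
When $n=2$ there are many tori \cite{Haskins,CM}. Haskins and Kapouleas constructed immersed surfaces of every odd genus \cite{HK1}, and Heller, Ouyang and Pedit recently found embedded surfaces of large genus \cite{HOP}. When $n\ge3$ the examples in the literature come from symmetry and product constructions \cite{HL,CLU,HK3,BOS}, or from gluing symmetric pieces \cite{HK2}, and their topology reflects this origin. The general theories of smoothing and gluing singularities \cite{Joyce,HP,Pacini,DG} take the cones as given.

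\paragraph{Gluing equators.}
Our starting point is Butscher's construction \cite{Butscher} of necklaces of equatorial $n$-spheres joined by Legendrian Lawlor necks. The two ends of such a neck lie at different heights along the Hopf fibre. Butscher makes room for this by a Hopf rotation of each sphere, which shifts its angle function. His necklaces are therefore contact-stationary but not minimal. We use the same spheres and necks, but create the heights by rotations in $SU(n+1)$, which preserve the angle function. We then use networks of spheres as supports for another Legendrian, whose shape is essentially arbitrary.

\subsection{The Main Theorem}

\paragraph{Preliminaries.}
Throughout, $n\ge3$ and $m=n+1$. The \emph{angle function} $\Theta\in\R/\pi\mathbb Z$ of a Legendrian immersion $f:L^n\to\Sph^{2n+1}\subset\C^m$ is defined by
$$\det\nolimits_\C(f,E_1,\dots,E_n)=\pm e^{i\Theta},$$
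where $E_1,\dots,E_n$ is an orthonormal tangent frame. The immersion is \emph{special} if $\Theta=0$. It is \emph{$\delta$-special}, for $0<\delta<\pi/2$, if $\Theta$ has a representative with $|\Theta|<\delta$. We then use this representative, and orient $L$ by requiring the plus sign.

We say that a closed connected manifold $\Lambda$ is the \emph{link of an isolated special Lagrangian singularity} if there is a special Lagrangian \emph{embedding} $F:(0,r_1)\times\Lambda\to\C^m\setminus\{0\}$ whose blow-ups $r^{-1}F(rs,x)$ converge smoothly on compact sets, as $r\to0$, to the cone $sf(x)$ over a special Legendrian immersion $f$.

\paragraph{The results.}
The answer to the first question is that closed solutions are dense among local ones.

\begin{mainthm}
Let $f:Y\to\Sph^{2n+1}$ be a special Legendrian immersion of a manifold without boundary, and let $K\subset Y$ be compact and connected. Then there are a neighbourhood $\mathcal U$ of $K$, special Legendrian immersions $f_j:\Lambda_j\to\Sph^{2n+1}$ of closed connected manifolds, and embeddings $\iota_j:\mathcal U\to\Lambda_j$, such that $f_j\circ\iota_j\to f$ in $C^\infty(\mathcal U)$.
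\end{mainthm}

For the second question, the only restriction on a proper piece of a link is the elementary one.

\begin{thm}\label{thm:top}
For a compact connected $n$-manifold $W$ with non-empty boundary, the following are equivalent.
\begin{enumerate}
\item $W$ is orientable and $TW\otimes\C$ is trivial.
\item $W$ embeds in a closed manifold that has a special Legendrian immersion into $\Sph^{2n+1}$.
\item $W$ embeds in the link of an isolated special Lagrangian singularity in $\C^{n+1}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:top}
Let $M$ be a closed, connected, orientable $n$-manifold.
\begin{enumerate}
\item $M$ is a connected summand of the link of an isolated special Lagrangian singularity if and only if $T(M\setminus\{\mathrm{pt}\})\otimes\C$ is trivial. This always holds when $n=3$ or $4$.
\item When $n=3$ the link can be taken to be a connected sum of copies of $\pm M$ and $\Sph^1\times\Sph^2$.
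\item For each $n\ge4$, every finitely presented group is a free factor of the fundamental group of such a link.
\end{enumerate}
\end{cor}

We do not prove that the closed Legendrians are embedded. Thus the special Lagrangians above are smooth and embedded away from one point, but their tangent cones may have self-intersections. The case $n=2$ is not treated.

All of these results rest on the following theorem. Its point is that $\delta$ does not depend on the geometry or topology of $L$.

\begin{thm}\label{thm:correct}
There is $\delta=\delta(n)>0$ with the following property. Let $f:L\to\Sph^{2n+1}$ be a $\delta$-special immersion of a closed connected manifold. Let $K\subsetneq L$ be empty, or a compact connected set near which $\Theta=0$. Then there are special Legendrian immersions $f_j$ of closed connected manifolds $\Lambda_j$ such that:
\begin{enumerate}
\item $\Lambda_j$ is made from finitely many copies of $L$ by removing disjoint balls, away from a fixed neighbourhood $\mathcal U$ of $K$, and identifying the boundary spheres in pairs;
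\item on one copy of $\mathcal U$, the maps $f_j$ converge smoothly to $f$.
\end{enumerate}
\end{thm}

\paragraph{The concept behind the construction.}
A cut-and-paste argument shows that any compact piece of a $\delta$-special Legendrian extends to a closed one, $L$. There is no control on the geometry of $L$, so one cannot expect to perturb it directly to a solution. Instead we insert into $L$ about $\eps^{-n}$ copies of a fixed many-ended neck of size $\eps$, called a \emph{plug}. If the free ends of the plugs are held still, they screen the linearized operator: an error in $\Theta$ of size $\delta$ moves $L$ only by a potential of size $O(\delta\eps^2)$.

Each free end is held still by a \emph{scaffold}, which is a finite tree of equators in which every inner sphere is pinned by its children. The leaves of the tree are equators of the form $tS_0$, where $S_0$ is the real equator and $t$ is diagonal. An anti-holomorphic reflection acts on each leaf as the antipodal map and removes its Jacobi fields. After an arbitrarily small adjustment these reflections generate a finite group, and the orbit of the configuration under this group is closed.

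\paragraph{Sources of the ideas.}
The normal coordinates and the Legendrian Lawlor neck are taken from \cite{Butscher}. Balancing a configuration of spheres goes back to Kapouleas \cite{Kapouleas}. Screening by many small holes is the `crushed ice' effect of Rauch and Taylor \cite{RT}. Special Lagrangians with many planar ends were first constructed by Pacini \cite{Pacini}; we need one with a rapidly decaying end. The use of $\Re z^{3/2}$ along a branch locus appears in \cite{Donaldson,He}. The final perturbation of the cone follows \cite{CHS,DG}. Isolated special Lagrangian singularities whose tangent cones have non-isolated singularities were constructed by Ye \cite{Ye}.

\section{Geometric Preliminaries}

\paragraph{Graphs.}
Let $F$ be a Lagrangian immersion into complex Euclidean space, with cubic form $A=\langle \mathrm{II}(\cdot,\cdot),i\,\cdot\rangle$. For a tangent vector field $v$, the map $F+iv$ pulls the Liouville form back to $-\langle v,dF\rangle+\frac12A(v,v,\cdot)$, up to a closed form. So $F+iv$ is Lagrangian if
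$$v-\tfrac12A(v,v,\cdot)^\sharp=\nabla U$$
for a function $U$. This equation determines a small $v$ whenever $|A||\nabla U|$ is small. We call $F+iv$ the \emph{graph} of $U$.

The graph of a function $u$ over a Legendrian immersion $f:L\to\Sph^{2n+1}$ is the link of the graph of $r^2u$ over the cone on $f$. Its position depends only on the $1$-jet of $u$. This gives a local contactomorphism $\mathcal J$ from a neighbourhood of the zero section of $J^1L$ to the sphere. Along the zero section, the derivative of $\mathcal J$ sends a covector $p$ to $ip^\sharp$.

The linearization of the Lagrangian angle is the Laplacian. Hence the graph of $u$ has angle
$$\Theta(u)=\Theta+\cL u+Q(u),\qquad \cL=\Delta+2m .$$
Write $|\cdot|^*_{k,\alpha}$ for the scale-invariant H\"older norm on a ball of radius comparable to $\rho\le1$. Suppose that $|\nabla^j\mathrm{II}|\le C_j\rho^{-1-j}$ on this ball. Rescaling by $\rho^{-1}$ and applying Taylor's theorem gives
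\begin{equation}\label{eq:Q}
|Q(u)-Q(u')|^*_{0,\alpha}\le C\rho^{-4}\big(|u|^*_{2,\alpha}+|u'|^*_{2,\alpha}\big)\,|u-u'|^*_{2,\alpha}
\end{equation}
whenever $|u|^*_{2,\alpha}$ and $|u'|^*_{2,\alpha}$ are small multiples of $\rho^2$. The same holds for Lagrangians in $\C^n$, with $\Delta$ in place of $\cL$.

\paragraph{Equators.}
Put $S_0=\Sph^{2n+1}\cap\R^m$. A \emph{special equator} is a sphere $S=gS_0$ with $g\in SU(m)$. Over $S$ we have
\begin{equation}\label{eq:arctan}
\Theta(u)=\tr\arctan\begin{pmatrix}2u&\nabla u\\ \nabla u&\nabla^2u+2uI\end{pmatrix}.
\end{equation}
We identify a Hermitian matrix $h$ with the function $h(z)=z^*hz$. Let $\cH(S)$ be the space of traceless Hermitian matrices that preserve the real span of $S$. By restriction, $\cH(S)$ is the space of spherical harmonics of degree two on $S$, which is the kernel of $\cL$.

\paragraph{Normal coordinates.}
Give $\C^n\times\R$ the coordinates $(\zeta,t)$, with $\zeta=x+iy$, and the contact form $dt+x\cdot dy-y\cdot dx$. We call $t$ the \emph{height}. A Legendrian in this space is \emph{special} if its projection to $\C^n$ has Lagrangian angle $0$ modulo $\pi$. A \emph{flat plane} is a special Legendrian that projects to an affine plane. The graph of $\psi$ over the flat plane $\R^n\times\{0\}$ is $(x+i\nabla\psi,\ 2\psi-x\cdot\nabla\psi)$. Graphs over other flat planes are defined using $SU(n)$ and Heisenberg translations.

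For $g\in SU(m)$ and $\ell>0$, the \emph{chart of scale $\ell$} centred at $p=g(1,0,\dots,0)$ is the contactomorphism
$$\Psi_\ell(\zeta,t)=e^{i\ell^2t}\,g\big(\sqrt{1-\ell^2|\zeta|^2},\ \ell\zeta\big).$$
Special equators through $p$ correspond to linear flat planes at height zero. Taylor expansion shows that the following hold on bounded subsets of the chart, up to errors that are $O(\ell)$ with all derivatives.
\begin{itemize}
\item The angle function is the Lagrangian angle of the projection to $\C^n$.
\item The graph of $\ell^2\psi(x/\ell)$ over $gS_0$, in normal coordinates $x$ at $p$, is the graph of $\psi$.
\item The rotation $\exp(i\ell^2h)$ is vertical translation by $h(p)$.
\end{itemize}

\paragraph{Flux.}
The action of $SU(m)$ gives the following conservation law.

\begin{lemma}\label{lem:flux}
For each traceless Hermitian $h$ there is an $(n-1)$-form $\beta_h$ on $\C^m$ such that $d\beta_h=h\sin\Theta\,d\mathrm{Vol}$ on every $\delta$-special Legendrian. If $\Sigma$ is an $n$-chain of bounded size in a chart centred at $p$, then
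$$\int_{\Psi_\ell(\partial\Sigma)}\beta_h=\ell^n\Big(h(p)\int_\Sigma\Im\,(d\zeta^1\wedge\dots\wedge d\zeta^n)+O(\ell|h|)\Big).$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the holomorphic volume form, $P$ the position vector field and $\xi(z)=ihz$. Put $\beta_h=m^{-1}\Re\,\iota_\xi\iota_P\Omega$. The flow of $\xi$ preserves $\iota_P\Omega$, and $d\iota_P\Omega=m\Omega$. Hence $d\beta_h=-\Re\,\iota_\xi\Omega$. At a point $z$ of a Legendrian, $\xi$ is $ih(z)z$ plus a complex combination of tangent vectors. So $\iota_\xi\Omega=ihe^{i\Theta}d\mathrm{Vol}$ there, which gives the first claim. Likewise $\ell^{-n}\Psi_\ell^*\iota_\xi\Omega=ih(p)\,d\zeta^1\wedge\dots\wedge d\zeta^n+O(\ell|h|)$, and Stokes' theorem gives the second.
\end{proof}

\section{Closing Up Almost Special Legendrians}

In this section $\delta\in(0,\pi/2)$ is arbitrary.

\begin{lemma}\label{lem:branch}
Let $B\subset L$ be a closed submanifold with a tubular neighbourhood $B\times\mathbb D$, where $\mathbb D\subset\C$ is the unit disc. Suppose that $f:L\to\Sph^{2n+1}$ is a $\delta$-special immersion off $B$, and that $f(b,w)=f_0(b,w^2)$ on $B\times\mathbb D$ for a $\delta$-special immersion $f_0$. Then $f$ can be changed in an arbitrarily small neighbourhood of $B$ to a $\delta$-special immersion of $L$.
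\end{lemma}

\begin{proof}
Write $z=w^2$. After composing $f_0$ with a diffeomorphism that fixes $B$ and is supported near it, we may assume that along $B$ the two real coordinate vectors of $z$ are orthonormal and normal to $B$, for the metric induced by $f_0$. Let $\chi(z)$ be a cut-off function equal to one near $0$, and consider the two-valued function $u=s\chi(z)\Re z^{3/2}$ for small $s>0$. Near $B$ its $1$-jet is given by
$$z=w^2,\qquad u=s\Re w^3,\qquad du=\tfrac32s\Re(w\,dz).$$
This is a smooth Legendrian immersion in the variables $(b,w)$. Composing the $1$-jet with the map $\mathcal J$ of $f_0$ gives a Legendrian immersion that agrees with $f$ where $\chi=0$.

Near $B$, the coordinate Hessian of $u$ consists of a traceless $2\times2$ block $T$ in the $z$-variables and is otherwise zero. Consider the compact set of Lagrangian planes consisting of the graphs of all such matrices and their limits. At a point of the zero section over $B$, the map $\mathcal J$ takes each of these planes to one with the same angle as $f_0$, because $\tr\arctan T=0$. By continuity there is $r>0$ such that the new immersion is $\delta$-special on $\{|z|\le r\}$ for all small $s$. On $\{|z|\ge r\}$ it converges smoothly to $f$ as $s\to0$.
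\end{proof}

\begin{prop}\label{prop:close}
Let $f:Y\to\Sph^{2n+1}$ be a $\delta$-special immersion of a manifold without boundary, and let $K\subset Y$ be compact. Then a neighbourhood of $K$ embeds in a closed manifold $L$ in such a way that $f$ extends to a $\delta$-special immersion of $L$.
\end{prop}

\begin{proof}
Call $K$ \emph{closable} if the conclusion holds. Near a point $y$, the immersion is the graph of a function of size $O(|x|^3)$ over its tangent equator, which has constant angle $\Theta(y)$. Cutting this function off at a small radius shows that $y$ has a closable neighbourhood. It therefore suffices to show that $K_1\cup K_2$ is closable when $K_1$ and $K_2$ are.

Let $\mathcal U_j\supset K_j$ be open sets that embed in closed $\delta$-special Legendrians $L_j$. Choose a compact smooth domain $V\subset\mathcal U_1\cup\mathcal U_2$ whose interior contains $K_1\cup K_2$. Choose a smooth function $g$ that is negative on $V\setminus\mathcal U_2$ and positive on $V\setminus\mathcal U_1$, and such that $0$ is a regular value of $g$ and of $g|_{\partial V}$. Then $\Sigma=V\cap\{g=0\}$ is a compact two-sided hypersurface in $\mathcal U_1\cap\mathcal U_2$. Its boundary $B$ lies in $\partial V$ and has trivial normal bundle.

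Slit $L_1$ and $L_2$ along their copies of $\Sigma$, and glue the negative side of each slit to the positive side of the other. The result is a closed manifold $L$ with a map to the sphere. This map is a $\delta$-special immersion off $B$, and it has the form $f(b,w^2)$ near $B$. The interior of $V$ embeds in $L\setminus B$, by sending $\{g\le0\}$ to $L_1$ and $\{g\ge0\}$ to $L_2$. Now apply Lemma \ref{lem:branch} away from $K_1\cup K_2$.
\end{proof}

\begin{lemma}\label{lem:hprin}
A connected, non-compact, orientable $n$-manifold $Y$ with $TY\otimes\C$ trivial has a $\delta$-special immersion into $\Sph^{2n+1}$.
\end{lemma}

\begin{proof}
We use Gromov's theorem that, on an open manifold, a diffeomorphism-invariant, locally integrable and microflexible differential relation has a solution whenever it has a formal solution. The relation defining Legendrian immersions has these three properties; see \cite{Gromov} and \cite[Chapter 13]{EM}. They pass to the relatively open, diffeomorphism-invariant subrelation $|\Theta|<\delta$. To find a formal solution, choose a Riemannian metric on $Y$ and a unitary trivialization $TY\otimes\C\to\C^n$. Multiply its first component by a function of modulus one, so that oriented orthonormal frames have determinant one. Then identify $\C^n$ with the contact hyperplane at $(1,0,\dots,0)$.
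\end{proof}

\section{The Building Blocks}

A complete special Legendrian in $\C^n\times\R$ has \emph{planar ends} if, outside a compact \emph{core}, it consists of finitely many graphs over flat planes of functions $\psi$ on $\{|x|\ge R_0\}$, with $\nabla^k\psi=O(|x|^{2-n-k})$ for all $k$.

\subsection{Lawlor Necks}

For $a_1,\dots,a_n>0$ put $P(\lambda)=\lambda^{-2}\big(\prod_j(1+a_j\lambda^2)-1\big)$. The Lawlor neck is parametrized by $(\lambda,\mu)\in\R\times\Sph^{n-1}$ as
$$\zeta^j=\mu^j\sqrt{a_j^{-1}+\lambda^2}\;e^{i\theta_j(\lambda)},\qquad \theta_j(\lambda)=\int_{-\infty}^\lambda\frac{ds}{(a_j^{-1}+s^2)\sqrt{P(s)}} .$$
It is special Lagrangian, and its lift has two planar ends. The first end is asymptotic to $\R^n$ and the second to $\diag(e^{i\phi_j})\R^n$, where $\phi_j=\theta_j(\infty)$. Up to dilation, these necks are parametrized continuously by all $\phi\in(0,\pi)^n$ with $\sum\phi_j=\pi$; see \cite{Lawlor,Joyce,Butscher}.

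On the Legendrian lift, $dt=-d\lambda/\sqrt P$. Let $\mathcal N_\phi$ be the lift, dilated so that its ends have heights $0$ and $-1$. Its \emph{waist} $\{\lambda=0\}$ bounds a solid ellipsoid in a plane of Lagrangian angle $\pi/2$. Orient the waist as the boundary of the first half of the neck, and let $Z(\phi)$ be the integral of $\Im(d\zeta^1\wedge\dots\wedge d\zeta^n)$ over the ellipsoid. Then $Z(\phi)\ne0$. By continuity, \emph{the sign of $Z(\phi)$ does not depend on $\phi$}.

\subsection{Plugs}

\begin{lemma}\label{lem:plug}
For every integer $N\ge2$ there is an immersed special Legendrian in $\C^n\times\R$ with planar ends, diffeomorphic to $\Sph^n$ minus $2N+1$ points, one of whose ends is the graph over $\R^n\times\{0\}$ of a function with $\nabla^k\psi=O(|x|^{-N-k})$.
\end{lemma}

We call this Legendrian the \emph{plug of order $N$}. The distinguished end is its \emph{main end}, and the others are its \emph{side ends}.

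\begin{proof}
The manifold is simply connected, so it suffices to construct its Lagrangian projection. Let the dihedral group of order $2N$ act on the first two coordinates of $\R^n$. Extend the rotations to $\C^n$ linearly and the reflections anti-linearly. This action preserves the special Lagrangian condition. The graph of a function over an invariant Lagrangian is invariant if the function is \emph{odd}, meaning that rotations preserve it and reflections change its sign.

Fix $y\in\R^n$ with trivial stabilizer, and let $T$ be large. Translate a fixed Lawlor neck by $Ty$, and cut off the potential of its first end at a small multiple of $T$. Make the corresponding modification of $\R^n$ at each point of the orbit of $Ty$. On the resulting invariant Lagrangian, let $\rho$ be one plus the distance to the nearest core. The angle is odd, has size $O(T^{-n})$, and is supported where $\rho$ is comparable to $T$.

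Since $0<\frac12<n-2$, the map $\Delta:\rho^{-1/2}C^{2,\alpha}\to\rho^{-5/2}C^{0,\alpha}$ between scale-invariant H\"older spaces is an isomorphism. Its inverse is bounded independently of $T$. Otherwise, rescale at points where $\rho^{1/2}|u|$ is nearly maximal. In the limit we obtain a non-zero harmonic function, either on the Lawlor neck and bounded by $C\rho^{-1/2}$, or on the complement of a finite set $E\subset\R^n$ and bounded by $C\dist(\cdot,E)^{-1/2}$. The singularities are removable, so both cases contradict the maximum principle. The angle has norm $O(T^{5/2-n})\to0$. Thus \eqref{eq:Q} and the contraction principle give an odd function whose graph is special Lagrangian.

Each end is now the graph of a function $\psi=O(|x|^{-1/2})$ with $\tr\arctan\nabla^2\psi=0$. Suppose that $\psi=O(|x|^{-\nu})$, with the corresponding bounds on derivatives, where $\nu\in\{\frac12,\frac32,\dots\}$. Then $\Delta\psi=O(|x|^{-3\nu-6})$, so $\psi$ is a decaying harmonic function plus $O(|x|^{-\nu-1})$. Decaying harmonic functions are $O(|x|^{2-n})$. Odd ones are $O(|x|^{2-n-N})$, since an odd polynomial vanishes on $N$ hyperplanes. On the main end $\psi$ is odd, and by averaging so is its harmonic part. Iteration gives the stated rates.
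\end{proof}

\subsection{Scaffolds}

Suppose that two special equators satisfy $S\cap S'=\{\pm p\}$. In a suitable orthonormal basis of $T_pS$ we have $T_pS'=\diag(e^{i\phi_j})T_pS$, where $\phi_j\in(0,\pi)$ and $\sum\phi_j\in\pi\mathbb Z$. We say that $(S,S')$ \emph{crosses at $p$ with sign $+1$} if this sum is $\pi$, and \emph{with sign $-1$} if it is $(n-1)\pi$. Exchanging $S$ and $S'$ reverses the sign, while replacing $p$ by $-p$ preserves it.

Here is the basic example. Let $A$ be real, symmetric and traceless, with kernel spanned by a unit vector $x$. For small $s>0$, the angle sum of $(S_0,e^{isA}S_0)$ at $x$ is $\pi$ times the number of negative eigenvalues of $A$.

A finite set of linear functionals on a vector space \emph{spans positively} if there is no non-zero vector on which they are all non-negative. This is an open condition. It implies that every functional is a combination of them with strictly positive coefficients.

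\begin{defn}
A \emph{scaffold} is a finite rooted tree, whose root is not a leaf, with a special equator $S_v$ at each vertex $v$. For each edge $e=(v,w)$ from a parent to a child, $(S_v,S_w)$ must cross at a point $p_e$ with a sign $s_e=\pm1$. In addition:
\begin{enumerate}
\item At each inner (non-leaf) vertex $v$, the pairs $\pm p_e$ on the edges to its children are distinct, and the functionals $h\mapsto s_eh(p_e)$ on $\cH_v:=\cH(S_v)$ span positively.
\item At each leaf $w$, we have $S_w=tS_0$ with $t\in SU(m)$ diagonal, and the coordinates of the crossing point on $S_w$ do not all have the same modulus.
\end{enumerate}
\end{defn}

The last condition says that $h(p_e)\neq0$ for some real, diagonal, traceless $h$.

\begin{prop}\label{prop:scaffold}
Every special equator $S$ is the root of a scaffold. Each scaffold extends to a continuous family of scaffolds, parametrized by the roots near $S$.
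\end{prop}

\begin{proof}
Let $\mathcal O$ be the set of roots, a subset of the connected manifold $SU(m)/SO(m)$.

\emph{Step 1: $\mathcal O$ is open.} Move all the inner spheres of a scaffold by one element of $SU(m)$ near the identity. In a chart at the crossing of a leaf with its parent, the projections of the two spheres to $\C^n$ still meet transversally at one point, over which their heights differ slightly. Moving the leaf by $e^{ish}$ changes this difference at a rate close to $h(p_e)$. By the implicit function theorem, a diagonal motion of the leaf restores the crossing. All the other conditions are open. This also proves the second assertion.

\emph{Step 2: $\mathcal O$ is not empty.} Let $\mathbf 1=(1,\dots,1)\in\R^m$ and $A=I-\mathbf 1\mathbf 1^T$. Consider vectors $x$ with one negative and $n$ positive coordinates such that
\begin{equation}\label{eq:seed}
\textstyle\sum x_j=1,\qquad\sum x_j^{-1}=m .
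\end{equation}
For such $x$, the matrix $D=I-\diag(x_j^{-1})$ is traceless, and $A-D=\diag(x_j^{-1})-\mathbf 1\mathbf 1^T$ has kernel $\R x$. For the form $\diag(x_j^{-1})$, the vector $x$ is positive and orthogonal to $\mathbf 1^\perp$. On $\mathbf 1^\perp$ this form agrees with $A-D$. Hence $A-D$ has exactly one negative eigenvalue.

To find solutions of \eqref{eq:seed}, take $x_1,\dots,x_n>0$ with sum $\sigma$ and sum of reciprocals $\tau$. A positive multiple of $(-a,x_1,\dots,x_n)$ is a solution if $1/\tau<a<\sigma$ and $(\sigma-a)(\tau-1/a)=m$. As $x_1\to0$ with the other coordinates fixed, this equation has one root tending to $0$ and another with $\sigma-a\to0$. Permuting coordinates and taking further limits, we see that the lines spanned by solutions accumulate at those spanned by $e_j$ and $e_j\pm e_k$, for all $j\ne k$. A traceless quadratic form that is non-negative on all these vectors is zero. So there are finitely many solutions whose evaluation functionals span positively, and none of which has all its coordinates of equal modulus.

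For diagonal traceless $D'$, write $e^{-isD'}e^{isA}S_0=e^{isM(s,D')}S_0$. Here $M$ is real, symmetric, traceless and smooth, with $M(0,D')=A-D'$. For each chosen $x$, the eigenvalue of $M$ near zero has non-zero derivative in $D'$ at $(0,D)$. Hence it vanishes along a curve $D(s)$ with $D(0)=D$. For small $s>0$, the root $e^{isA}S_0$ and the leaves $e^{isD(s)}S_0$ form a scaffold, with all signs equal to $-1$.

\emph{Step 3: $\mathcal O$ is everything.} Otherwise some small open geodesic ball in $\mathcal O$ has a boundary point $S\notin\mathcal O$. Use unitary coordinates in which $S=S_0$. Then there is a real, symmetric, traceless $A_0\ne0$ such that $e^{isA}S\in\mathcal O$ for small $s>0$ whenever $\tr(AA_0)>0$.

Since $A_0$ is not scalar, the restriction of its quadratic form to $x^\perp$ is not scalar for a dense set of $x\in S$. For such $x$, choose an orthonormal basis $y_1,\dots,y_n$ of $x^\perp$ with $A_0(y_1,y_1)>A_0(y_2,y_2)$. For small $\eta>0$ put
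$$A_\pm=y_1y_1^T-y_2y_2^T\pm\eta\sum_{j\ge3}\big(y_jy_j^T-y_1y_1^T\big).$$
These matrices are traceless, have kernel $\R x$, and satisfy $\tr(A_\pm A_0)>0$. They have one and $n-1$ negative eigenvalues respectively. Thus $S$ crosses members of $\mathcal O$ at $x$ with either sign.

Choose such points whose evaluations form a basis of $\cH(S)^*$, and use the sign $+1$ at each. Next to each choose a second such point, and use the sign $-1$. The resulting functionals span positively. Attaching scaffolds to the corresponding members of $\mathcal O$ shows that $S\in\mathcal O$, a contradiction.
\end{proof}

\paragraph{Balancing a scaffold.}
Fix a scaffold and a point $p$ on its root. The \emph{marked points} of $S_v$ are the crossing points on it, together with $p$ if $v$ is the root. Working outwards from the root and replacing $p_e$ by $-p_e$ where necessary, we make the marked points on each sphere distinct.

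Each edge $e=(v,w)$ determines a Lawlor neck, whose first end corresponds to $S_v$ if $s_e=1$ and to $S_w$ if $s_e=-1$. Let $Z_e$ be its constant $Z(\phi)$. Given positive numbers $c=(c_e)$, define a functional on $\cH_v$ for each inner vertex $v$ by
\begin{equation}\label{eq:force}
F_v[c](h)=\sum_{e=(v,w)}s_eZ_ec_e^{n/2}h(p_e)\;-\sum_{e=(v',v)}s_eZ_ec_e^{n/2}h(p_e).
\end{equation}
The second sum has one term, or none at the root. By positive spanning we can choose $c_e^0>0$, working outwards, so that $F_v[c^0]=0$ for every inner $v$. Working outwards again, choose traceless Hermitian matrices $h_v$, zero at the root and diagonal at the leaves, such that
$$s_e(h_v-h_w)(p_e)=c_e^0\qquad\text{for every edge }e=(v,w).$$

The space of pairs $(S,p)$ is compact. By Proposition \ref{prop:scaffold}, we can therefore take all these data from finitely many compact families that depend only on $n$. Fix $r_0>0$ much smaller than the distance between any two marked points on one sphere.

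\section{The Approximate Solutions}

\subsection{Attaching a Planar End to an Equator}

Place a model with planar ends in the sphere by a chart $\Psi_\ell$. Consider one end, the graph of $\psi$ over a flat plane $\Pi$. Let $\ell\le\gamma\ll1$. We say that a special equator $S$ is \emph{$\gamma$-close} to this end if, on bounded subsets of the chart, $S$ is the graph over $\Pi$ of a function that is $O(\gamma)$ with all derivatives.

In that case choose normal coordinates $x$ on $S$ such that $x/\ell$ agrees with the coordinates of $\Pi$ up to $O(\gamma)$. Take the graph over $S\setminus\{|x|<R_0\ell\}$ of $\ell^2\psi(x/\ell)$, cut off to zero between $|x|=r_0/2$ and $|x|=r_0$. Over the annulus $R_0\le|x|/\ell\le2R_0$, this graph and the end of the model have potentials that differ by $O(\gamma)$ in the chart. Interpolate between the two potentials there. The result is a smooth Legendrian with
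\begin{equation}\label{eq:attach}
\Theta=O(\gamma)\ \text{ on the core and the annulus},\qquad \Theta=O\big(|x|(\ell/|x|)^n\big)\ \text{ for }|x|\ge2R_0\ell,
\end{equation}
in scale-invariant H\"older norms. The second estimate follows from \eqref{eq:arctan}. Indeed, for $|x|\le r_0/2$ the matrix there differs by this amount from $\diag(0,\nabla^2\psi(x/\ell))$, and $\tr\arctan\nabla^2\psi=0$. In the cut-off region the matrix is $O(\ell^n)$.

\subsection{Assembling the Approximate Solutions}\label{sec:assemble}

The construction depends on the order $N$ of the plug and on a large number $R$. Both will be fixed in terms of $n$ in Section \ref{sec:solve}. We set
$$\delta=R^{-N}.$$
Let $f$, $L$ and $K$ be as in Theorem \ref{thm:correct}. If $K$ is empty, put $\cD=\emptyset$. Otherwise choose a connected smooth open domain $\cD\supset K$ with non-empty boundary, such that $\Theta=0$ near its closure. Dirichlet eigenvalues decrease strictly as a domain grows. So we can arrange that
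\begin{equation}\label{eq:dirichlet}
\cL\text{ has no kernel on $\cD$ with Dirichlet boundary conditions.}
\end{equation}
Finally, let $\eps>0$ be small, and put
$$\kappa=|\log\eps|,\qquad\beps=\kappa\eps .$$
Until the end of the proof of Theorem \ref{thm:correct}, constants $C$ depend only on $n$ and the plug. The symbol $o(1)$ refers to $\eps\to0$ with $L$, $\cD$ and $R$ fixed.

\paragraph{Step 1. The plugs.}
Choose a maximal $R\eps$-separated subset $\cC$ of $L\setminus\cD$. For $z\in\cC$ choose a chart of scale $\eps$ centred at $f(z)$, in which the tangent plane of $L$ is $e^{i\Theta(z)/n}\R^n$. Over $\{|x|\le R\}$, this sheet of $L$ is the graph of $\frac12\tan(\Theta(z)/n)|x|^2+o(1)$. Replace the part over $\{|x|\le R/8\}$ by the plug, and interpolate between the potential of its main end and that of $L$ over $\{R/8\le|x|\le R/4\}$. The angle on this annulus is at most $CR^{-N}+o(1)$, in the scale-invariant H\"older norm. We call what remains of $L$, together with the main ends, the \emph{main part}.

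\paragraph{Step 2. The scaffolds.}
For each side end of each plug, let $p$ be the image of the origin of its flat plane. The image of the plane has angle $O(\eps)$ at $p$, so there is a special equator through $p$ that is $\eps$-close to this end. Choose a balanced scaffold with this root and marked point.

Each scaffold carries a parameter $q=(q_v)$, with $q_v\in\cH_v$ at inner vertices and $q_v=0$ at leaves. It ranges over the ball
\begin{equation}\label{eq:ball}
|q|\le\kappa^{-9/4}.
\end{equation}
Move each $S_v$ by $\exp\big(i\beps^2(h_v+q_v)\big)$. Each leaf is then $tS_0$ for a diagonal $t\in SU(m)$ that does not depend on $q$. Replace $t$ by a diagonal element $t_w\in SU(m)$ \emph{of finite order} at distance at most $\eps^3$ from it.

\paragraph{Step 3. The necks.}
The root has moved by $O(\eps^2\kappa^{-1/4})$. So it is $\kappa^{-1/4}$-close to its side end, and we attach it. For an edge $e=(v,w)$, put
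$$c_e(q)=c_e^0+s_e(q_v-q_w)(p_e).$$
In a chart of scale $\beps$ at $p_e$, the two moved spheres are $\beps$-close to flat planes at heights $(h_v+q_v)(p_e)$ and $(h_w+q_w)(p_e)$. These are the planes of a vertical translate of the Lawlor neck of $e$, dilated by $c_e(q)^{1/2}$. Attach both ends of this neck.

\subsection{Closing Up by Symmetry}

On each leaf keep only the closed hemisphere centred at its neck. This gives an immersed manifold $\Lambda_0$, diffeomorphic to $L$ with finitely many disjoint open balls removed. For each leaf $w$ define
$$\sigma_w(z)=-t_w^2\,\bar z .$$
This anti-linear involution acts on $t_wS_0$ as the antipodal map. Let $G$ be the group generated by all the $\sigma_w$. Its linear elements form a subgroup of index two, generated by the commuting elements $t_w^2t_{w'}^{-2}$ of finite order. So $G$ is finite.

The \emph{approximate solution} $\apx$ is the quotient of $G\times\Lambda_0$ in which $(g,x)$ is identified with $(g\sigma_w,\sigma_wx)$ whenever $x$ lies on the boundary sphere of the leaf $w$. We immerse the copy $\{g\}\times\Lambda_0$ by composing with $g$. At each seam two opposite hemispheres of one equator meet, so the immersion is smooth. The manifold $\apx$ is closed and connected, $G$ acts freely on it, and it has the form required in Theorem \ref{thm:correct}. The immersion depends continuously on the parameters $q$. All estimates below are uniform in $q$.

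Call a function on $\apx$ \emph{equivariant} if the linear elements of $G$ preserve it and the anti-linear elements change its sign. The angle function is equivariant. If $u$ is equivariant, then its graph is $G$-invariant and $\Theta(u)$ is equivariant. On each leaf, an equivariant function is odd under the antipodal map.

\section{Setting Up the Analysis}

Define
$$\rho(x)=\min\Big\{r_*,\ \eps+\dist(x,\text{cores of plugs}),\ \beps+\dist(x,\text{cores of necks})\Big\}.$$
Here distances are intrinsic, and `necks' refers to Step 3. The constant $r_*\le r_0$ is chosen, depending on $L$, so that $|\nabla^j\mathrm{II}|\le C\rho^{-1-j}$ on $\apx$ for $j\le3$ and all small $\eps$. Then \eqref{eq:Q} and the Schauder estimates hold on the balls $B_{\rho(x)/2}(x)$, with constants independent of $L$, $R$ and $\eps$.

The weight function is
$$\omega=\begin{cases}\eps^2(\rho/\eps)^{1/2}&\text{on the copies of the main part,}\\ \eps^2(\rho/\eps)^{-1/2}&\text{elsewhere.}\end{cases}$$
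The two formulas agree on the cores of the plugs. Let $\mathcal X$ and $\mathcal Y$ be the spaces of equivariant functions with the norms
$$\|u\|_{\mathcal X}=\sup\omega^{-1}|u|^*_{2,\alpha},\qquad\|g\|_{\mathcal Y}=\sup\,(\rho/\eps)^{1/4}\rho^2\omega^{-1}|g|^*_{0,\alpha},$$
where the local norms are taken on the balls above. Since $\omega\rho^{-2}\le(\eps/\rho)^{3/2}$, estimate \eqref{eq:Q} gives, for small $u,u'\in\mathcal X$,
\begin{equation}\label{eq:Qglobal}
\|Q(u)-Q(u')\|_{\mathcal Y}\le C\big(\|u\|_{\mathcal X}+\|u'\|_{\mathcal X}\big)\|u-u'\|_{\mathcal X}.
\end{equation}

On each inner sphere $S_v$ choose a bump function $\chi_v\ge0$ of fixed shape, supported at distance at least $2r_0$ from the marked points. For $k_v\in\cH_v$, we transfer $\chi_vk_v$ to the moved sphere and extend it equivariantly. We shall first solve $\Theta(u)=\sum\chi_vk_v$, and then choose the parameters so that every $k_v$ vanishes.

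\section{The Linear Analysis}

\subsection{The Screening Estimate}

Rescale $\apx$ by $\eps^{-1}$ around a plug and let $\eps\to0$. A subsequence converges to a Riemannian manifold $\cM$ of the following form. There are a set $E$, equal to $\R^n$ or to a closed half-space, and an $R$-separated set $\cC\subset E$ that comes within distance $R$ of every point of $E$. The manifold $\cM$ is $\R^n$ with each ball $B_{R/4}(z)$, $z\in\cC$, replaced by a plug as in Step 1, with complete side ends. We take $R$ large enough that, beyond a fixed distance from $\cC$, the metric of the main part is within a factor of two of the flat metric. On $\cM$ the function $\rho$ is one plus the distance to the cores, and $\omega=\rho^{\pm1/2}$.

\begin{lemma}\label{lem:screen}
There are an exponent $a$ depending only on $n$, and a constant $C_1$ depending only on $n$ and the plug, with the following property. If $u/\omega$ is bounded on $\cM$ and $|\Delta u|\le\omega\rho^{-2}$, then $|u|\le C_1R^a\omega$.
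\end{lemma}

\begin{proof}
Let $d$ be the Euclidean distance to $E$. For $s\ge R$, let $\cM_s$ be $\cM$ with the flat half-space $\{d>s\}$ removed; if $E=\R^n$, nothing is removed. Then $M=\sup_{\cM_R}|u|$ is finite.

On $\{d>R\}$ the function $\rho$ is comparable to $d$, and $\Delta d^{1/2}=-\frac14d^{-3/2}$. Since $u$ grows sublinearly, the Phragm\'en--Lindel\"of principle applies there. Far out on a side end, $\Delta|x|^{-1/2}\le-c|x|^{-5/2}$ with $c>0$, because $n\ge3$. These two barriers give
\begin{equation}\label{eq:barriers}
|u|\le M+Cd^{1/2}\ \text{ on }\{d>R\},\qquad|u|\le C(M+1)\rho^{-1/2}\ \text{ on the side ends}.
\end{equation}
It remains to prove $M\le CR^a$, and we may assume $M>3$.

By \eqref{eq:barriers} there is $R_1$, depending only on the plug, such that $|u|\le(M+1)/2$ on the part of each side end where $\rho\ge R_1$. After changing the sign of $u$ if necessary, choose $x\in\cM_R$ with $u(x)>M-1$. Then $x$ does not lie in such a part. For a suitable constant $C$, the function
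$$V=M+CR^{1/2}-u$$
is positive and satisfies $|\Delta V|\le\rho^{-2}V$ on $\cM_{2R}$. Moreover $V(x)\le 1+CR^{1/2}$.

Suppose that $x$ lies in the main part, and let $z$ be the nearest point of $\cC$, so that $|x-z|\le2R$. For each $y$ on the segment from $x$ to $z$, the point $z$ is also the nearest one to $y$. Increase $R_1$ if necessary. As long as $|y-z|\ge R_1$, Harnack's inequality holds for $V$ on $B_{|y-z|/8}(y)$ with a constant that depends \emph{only on $n$}. A chain of at most $C(n)\log R$ such balls joins $x$ to a fixed compact part of the plug at $z$. If $x$ is not in the main part, it already lies in such a compact part.

Apply Harnack's inequality once more on this compact part, with a constant depending on the plug. We reach a point $y$ on a side end with $\rho(y)=R_1$. Thus for some $a_0=a_0(n)$,
$$\tfrac12(M-1)\le V(y)\le CR^{a_0}V(x)\le CR^{a_0+1/2}.$$
Take $a=a_0+\frac12$.
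\end{proof}

\subsection{The Linear Estimate}

\begin{prop}\label{prop:linear}
If $\eps$ is small enough, then for every $g\in\mathcal Y$ there are unique $u\in\mathcal X$ and $k_v\in\cH_v$ such that
\begin{equation}\label{eq:linear}
\cL u=g+\sum_v\chi_vk_v,\qquad\int_{S_v}\chi_v\,u\,h=0\quad\text{for all inner $v$ and all }h\in\cH_v .
\end{equation}
They satisfy $\|u\|_{\mathcal X}\le CR^a\|g\|_{\mathcal Y}$ and $\max_v|k_v|=o(1)\|g\|_{\mathcal Y}$.
\end{prop}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimates. Testing the equation against $\chi_vk_v$ gives
$$|k_v|\le C\sup_{\operatorname{supp}\chi_v}\big(|u|+|g|\big).$$
Together with the Schauder estimates, this yields $\|u\|_{\mathcal X}\le C(\sup|u|/\omega+\|g\|_{\mathcal Y})$. It is therefore enough to show that $\sup|u|/\omega\le2C_1R^a\|g\|_{\mathcal Y}$ for small $\eps$.

If this fails, there is a sequence $\eps\to0$ with solutions such that $\sup|u|/\omega=1$ and $\|g\|_{\mathcal Y}\le(2C_1R^a)^{-1}$. Let the supremum be attained at $x$. We pass to subsequences as needed.

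\medskip\noindent\textsc{Case 1:} $\rho(x)/\eps$ is bounded.

Since $\beps/\eps\to\infty$, the point $x$ lies within $O(\eps)$ of a plug. Then $\eps^{-2}u$ converges to a function on a manifold $\cM$, with $\sup|u|/\omega=1$ and $|\Delta u|\le(2C_1R^a)^{-1}\omega\rho^{-2}$. This contradicts Lemma \ref{lem:screen}.

\medskip\noindent\textsc{Case 2:} $\rho(x)/\eps\to\infty$ and $\rho(x)\to0$.

Rescale the metric by $\rho(x)^{-1}$ and divide $u$ by $\omega(x)$. Because of the factor $(\rho/\eps)^{1/4}$ in the norm of $\mathcal Y$, the limit is a non-zero harmonic function. If $x$ lies in the main part, then it lies in $\cD$ and approaches $\partial\cD$. The limit is then defined on a half-space and bounded by a multiple of the square root of the distance to the boundary. It vanishes by odd reflection and Liouville's theorem. Otherwise the limit is defined on a Lawlor neck or on $\R^n\setminus\{0\}$, and is bounded by a multiple of $\rho^{-1/2}$. It vanishes as in Lemma \ref{lem:plug}.

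\medskip\noindent\textsc{Case 3:} $\rho(x)$ is bounded below.

Divide $u$ by $\omega(x)$. Again $g$ disappears in the limit, and the limit of $u$ is non-zero. If $x$ lies in the main part, the limit solves $\cL u=0$ on $\cD$ and tends to zero at $\partial\cD$. This contradicts \eqref{eq:dirichlet}.

Otherwise the limit is defined on a punctured equator. Its singularities are $O(\dist^{-1/2})$, hence removable. On a leaf it is an odd solution of $\cL u=0$, so it vanishes because the kernel of $\cL$ consists of even functions. On an inner sphere it solves $\cL u=\chi_vk$ with $k\in\cH_v$. Integrating against $k$ shows that $k=0$. Hence $u\in\cH_v$, and the orthogonality condition in \eqref{eq:linear} gives $u=0$.
\end{proof}

\section{The Non-Linear Analysis}

\subsection{Solving Modulo the Jacobi Fields}\label{sec:solve}

\begin{lemma}\label{lem:error}
For small $\eps$, the angle function of $\apx$ satisfies $\|\Theta\|_{\mathcal Y}\le CR^{2-N}$.
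\end{lemma}

\begin{proof}
On the main part, the weight in the norm is $(\rho/\eps)^{7/4}$. There $\Theta$ is supported in $\{\rho\le CR\eps\}$, and its scale-invariant H\"older norm is at most $CR^{-N}+o(1)$. This contributes at most $CR^{2-N}$.

Elsewhere the weight is $(\rho/\eps)^{11/4}$. By \eqref{eq:attach}, the cores and annuli of the plugs contribute $O(\kappa^{-1/4})$, and those of the necks contribute $O(\kappa^{11/4}\beps)$. Since $n\ge3$, the rest of each sphere contributes at most
$$C\rho\,(\beps/\rho)^n(\rho/\eps)^{11/4}\le C\kappa^n\rho\,(\eps/\rho)^{1/4}\le C\kappa^n\eps^{1/4}.$$
All three terms are $o(1)$.
\end{proof}

Let $\mathcal R g=u$ be the solution operator of \eqref{eq:linear}. Consider the map $u\mapsto-\mathcal R(\Theta+Q(u))$ on a ball of radius $CR^{a+2-N}$ in $\mathcal X$. By Proposition \ref{prop:linear} and Lemma \ref{lem:error}, we can choose $C$ so that it sends $0$ into the ball of half this radius. By \eqref{eq:Qglobal}, its Lipschitz constant is at most $CR^{2a+2-N}$.

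The exponent $a$ does not depend on the plug. So we can now \emph{fix} an integer $N>2a+2$, then the plug of order $N$, and then $R$ so large that the radius is small and the Lipschitz constant is below $\frac12$. These choices, and hence $\delta=R^{-N}$, depend only on $n$.

For all small $\eps$ and all parameters in \eqref{eq:ball}, the contraction principle gives $u$ and $k_v$, depending continuously on the parameters, with
\begin{equation}\label{eq:mod}
\Theta(u)=\sum_v\chi_vk_v,\qquad\|u\|_{\mathcal X}\le1,\qquad\max_v|k_v|=o(1).
\end{equation}

\subsection{Balancing}

\begin{prop}\label{prop:balance}
For small $\eps$, the parameters can be chosen so that every $k_v$ in \eqref{eq:mod} vanishes.
\end{prop}

\begin{proof}
For an inner vertex $v$, cut $\apx$ along the waists of the necks attached to $S_v$. If $v$ is a root, cut also along the boundary of the side end attached to it. Let $\Lambda_v$ be the graph of $u$ over the resulting piece that contains the support of $\chi_v$. Define
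$$\Phi_v(h)=\beps^{-n}\int_{\Lambda_v}h\sin\Theta(u)\,d\mathrm{Vol}=\beps^{-n}\int_{\partial\Lambda_v}\beta_h,\qquad h\in\cH_v .$$

We evaluate the boundary terms by Lemma \ref{lem:flux}. On the core of a neck, $\omega=\eps^2\kappa^{-1/2}=\beps^2\kappa^{-5/2}$. So in the chart of scale $\beps$, passing to the graph moves the waist by $O(\kappa^{-5/2})$ in $C^1$. The boundary component on a side end has size $O(\eps)$, so it contributes $O(\kappa^{-n})|h|$. With the notation \eqref{eq:force}, it follows that
\begin{equation}\label{eq:Phi}
\Phi_v=F_v[c(q)]+O(\kappa^{-5/2}).
\end{equation}
Here $q$ is the parameter of the scaffold containing $v$, and the error is uniform in the parameters of all the scaffolds.

Sum over the inner vertices of one scaffold and use $F_v[c^0]=0$. This gives
$$\sum_vF_v[c(q)](q_v)=\sum_eZ_e\Big(c_e(q)^{n/2}-(c^0_e)^{n/2}\Big)\big(c_e(q)-c_e^0\big).$$
The linear map $q\mapsto c(q)-c^0$ is injective. Indeed, suppose that it vanishes at $q$, and that $q_w=0$ for all children $w$ of $v$. Then $q_v$ is annihilated by a spanning set of functionals, so $q_v=0$. Induction from the leaves gives $q=0$.

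All the $Z_e$ have the same sign, which we denote by $\varsigma$. Hence there is $b=b(n)>0$ such that
$$\varsigma\sum_v\Phi_v(q_v)\ge b|q|^2-C\kappa^{-5/2}|q|.$$
For small $\eps$ this is positive when $|q|=\kappa^{-9/4}$. On the product of the balls \eqref{eq:ball}, consider the map that sends each $q$ to the nearest-point projection of $q-\varsigma\Phi$ onto its ball. By Brouwer's theorem it has a fixed point. The inequality shows that no component of this fixed point lies on the boundary of its ball. So every $\Phi_v$ vanishes there.

Finally take $h=k_v$. On $\Lambda_v$ we have $\Theta(u)=\chi_vk_v$, and over the support of $\chi_v$ the graph is $o(1)$-close to $S_v$ in $C^1$. Thus
$$0=\beps^n\Phi_v(k_v)=\int_{S_v}\chi_vk_v^2+o(1)|k_v|^2,$$
which forces $k_v=0$.
\end{proof}

\subsection{The Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:correct}]
With the parameters given by Proposition \ref{prop:balance}, the graph of $u$ over $\apx$ has angle zero. It is smooth by elliptic regularity. Let $\mathcal U$ be a neighbourhood of $K$ whose closure lies in $\cD$. For small $\eps$, the copy of the main part indexed by the identity of $G$ agrees with $f$ near the closure of $\mathcal U$. There $u\to0$ in $C^{2,\alpha}$ as $\eps\to0$, because $\omega\le\eps^{3/2}$ and $\rho$ is bounded below. Interior estimates for the equation $\Theta(u)=0$ give convergence in $C^\infty$.
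\end{proof}

\begin{proof}[Proof of the Main Theorem]
Apply Proposition \ref{prop:close} with $\delta=\delta(n)$, and let $L$ be the component containing $K$. Its angle function vanishes near $K$. If $K=L$ there is nothing to prove. Otherwise apply Theorem \ref{thm:correct}.
\end{proof}

\section{Embeddedness and Topology of the Singularities}

\subsection{Separating the Sheets of a Cone}

\begin{prop}\label{prop:isolated}
If $f:\Lambda\to\Sph^{2n+1}$ is a special Legendrian immersion of a closed connected manifold, then $\Lambda$ is the link of an isolated special Lagrangian singularity, whose blow-up is the cone over $f$.
\end{prop}

\begin{proof}
In this proof constants may depend on $f$ and on the number $\mu$ chosen below. Since $f$ is minimal, it is real analytic for a suitable analytic structure on $\Lambda$. Fix $d>0$ so small that every perturbation of the cone which is small in the scale-invariant $C^1$ norm is injective on each set $(r/2,2r)\times B_{3d}(x)$.

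\emph{Step 1: harmonic functions that separate points.} Let $\varphi_j$ be an orthonormal basis of eigenfunctions of $-\Delta$ on $\Lambda$, with eigenvalues $\nu_j^2=\lambda_j(\lambda_j+n-1)$, where $\lambda_j,\nu_j\ge0$. Let $V$ be the span of the harmonic functions $r^{\lambda_j}\varphi_j$ with $\mu\le\nu_j\le3\mu/2$. Their exponents satisfy $\mu-n\le\lambda_j\le3\mu/2$.

Take a bump function $\chi\ge0$ on $(1,3/2)$, and put
$$b_j=\mu^{-1}\big(\lambda_j\varphi_j(x),\,d\varphi_j(x),\,\lambda_j\varphi_j(y),\,d\varphi_j(y)\big).$$
The operator $\chi(\sqrt{-\Delta}/\mu)$ is a semiclassical pseudodifferential operator with principal symbol $\chi(|\xi|)$; see \cite[Chapter 14]{Zworski}. Also $\lambda_j=\nu_j+O(1)$. So as $\mu\to\infty$, the matrix $\mu^{-n}\sum_j\chi(\nu_j/\mu)\,b_j\otimes b_j$ converges, uniformly on $\{\dist(x,y)\ge d\}$, to a block diagonal matrix. Its two blocks equal $(2\pi)^{-n}\int\chi(|\xi|)\diag(|\xi|^2,\xi\otimes\xi)\,d\xi$, which is positive definite.

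Fix a large $\mu$. Then the $b_j$ span. By compactness and scaling, the map
\begin{equation}\label{eq:jets}
V\ni U\mapsto\big(\nabla U(p),\nabla U(p')\big)\quad\text{has a right inverse of norm at most }Cr^{1-3\mu/2}
\end{equation}
whenever $p=(r,x)$ and $p'=(r',y)$ satisfy $r\le1$, $\dist(x,y)\ge d$, and $r'/r$ is close to one.

\emph{Step 2: special Lagrangian perturbations.} Choose $\gamma$ different from all the $\lambda_j$, with $3\mu/2+1<\gamma<2(\mu-n)-2$. On the complete cone, $\Delta:r^\gamma C^{2,\alpha}\to r^{\gamma-2}C^{0,\alpha}$ is an isomorphism. For $U\in V$ we have $Q(U)=O(r^{2(\mu-n)-4})$. So if $\eta(r)$ is a cut-off function that equals one near $0$ and has small enough support, the equation $\Delta U_1=-\eta\,Q(U+U_1)$ can be solved by contraction in the unit ball of $r^\gamma C^{2,\alpha}$. For small $r$, the graph $F_U$ of $U+U_1$ is special Lagrangian and
$$F_U=E_U+O(r^{3\mu/2}),\qquad\text{where }E_U(r,x)=rf(x)+i\nabla U(r,x).$$

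\emph{Step 3: the choice of $U$.} For a small $r_1$, consider the triples $(U,p,p')$ with
$$|U|<2,\quad 0<r<r_1,\quad r/2<r'<2r,\quad\dist(x,y)>d,\quad E_U(p)=E_U(p').$$
The last equation forces $r'/r$ to be close to one. It is also transverse. Indeed, varying $p'$ gives the tangent directions of the second sheet, and by \eqref{eq:jets} varying $U$ with $\nabla U(p)$ fixed gives complementary directions. So the triples form a manifold of dimension $\dim V$, or the empty set. Let $\mathcal Z\subset V\times(0,r_1)$ be its image under $(U,p,p')\mapsto(U,r)$.

The set $\mathcal Z$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, and $\dim\mathcal Z\le\dim V$. The frontier $\overline{\mathcal Z}\setminus\mathcal Z$ of a non-empty definable set has smaller dimension than the set itself \cite{vdDM}. Hence we can choose $U$ with $|U|<1$ and $(U,0)\notin\overline{\mathcal Z}$.

\emph{Step 4: embeddedness.} Suppose that $F_U(p)=F_U(p')$ for pairs $p\ne p'$ that approach the vertex. Then $r'/r\to1$, and $\dist(x,y)\ge3d$ by the choice of $d$. Moreover $|E_U(p)-E_U(p')|\le Cr^{3\mu/2}$. Project $E_U(p)$ to the sheet of the cone through $p'$. This gives $E_U(p)=r''f(y'')+i\xi$, where $\xi$ is tangent to the cone at a point $p''=(r'',y'')$, and
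$$\dist(p'',p')+|\xi-\nabla U(p'')|\le Cr^{3\mu/2}.$$
By \eqref{eq:jets} there is $U'\in V$ with $|U'-U|\le Cr$, $\nabla U'(p)=\nabla U(p)$ and $\nabla U'(p'')=\xi$. Then $(U',r)\in\mathcal Z$, and these points converge to $(U,0)$. This is a contradiction.

So $F_U$ is an injective immersion for small $r$. Since $|F_U|/r\to1$, it is an embedding once the interval is shrunk. Its blow-ups converge to the cone, smoothly by elliptic regularity.
\end{proof}

\subsection{The Topology of Links}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Statements 2 and 3 are equivalent by Proposition \ref{prop:isolated} and the definition of a link.

Assume statement 2. Then $W$ is orientable, and $(TW\oplus\R)\otimes\C$ is trivial because the cone is Lagrangian. A stably trivial complex bundle of rank $n$ over a complex of dimension at most $n$ is trivial. This gives statement 1.

Assume statement 1. Attach an open collar to $W$, and apply Lemma \ref{lem:hprin} and Proposition \ref{prop:close} with $\delta=\delta(n)$. This embeds $W$ in a closed connected $\delta$-special Legendrian $L$. Theorem \ref{thm:correct} gives a closed special Legendrian that contains $L$ with finitely many disjoint closed balls removed. An isotopy of $L$ moves these balls into the non-empty open set $L\setminus W$. So $W$ embeds in their complement.
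\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The manifold $M$ is a connected summand of $\Lambda$ exactly when the complement $W$ of an open ball in $M$ embeds in $\Lambda$. So the criterion in statement 1 follows from Theorem \ref{thm:top}. If $n\le4$, then $W$ has the homotopy type of a complex of dimension at most three. Complex bundles of a given rank on it are classified by their determinants, and $\det(TW\otimes\C)$ is trivial.

For statement 2, the theorem of Hilden and Montesinos \cite{Hilden,Montesinos} presents $M$ as a simple three-fold branched cover of $S_0=\Sph^3$. Along the ramification curve, the covering has the form $(b,w)\mapsto(b,w^2)$ for a suitable framing. Lemma \ref{lem:branch} therefore gives a $\delta$-special immersion of $M$ itself. Now apply Theorem \ref{thm:correct} with $K=\emptyset$, followed by Proposition \ref{prop:isolated}. The resulting link is orientable, so it is a connected sum of the stated form.

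For statement 3, embed a finite $2$-complex with the given fundamental group in $\R^{n+1}$. The boundary of a smooth regular neighbourhood is stably parallelizable and has the same fundamental group. Apply statement 1 to it.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BOS} A. Bhattacharya, G. Orriols and A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\bibitem{Butscher} A. Butscher, \emph{Equivariant gluing constructions of contact stationary Legendrian submanifolds in $\Sph^{2n+1}$}, arXiv:math/0608275.

\bibitem{CHS} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. \textbf{48} (1984).

\bibitem{CM} E. Carberry and I. McIntosh, \emph{Minimal Lagrangian 2-tori in $\mathbb{CP}^2$ come in real families of every dimension}, J. London Math. Soc. \textbf{69} (2004).

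\bibitem{CLU} I. Castro, H. Li and F. Urbano, \emph{Hamiltonian-minimal Lagrangian submanifolds in complex space forms}, Pacific J. Math. \textbf{227} (2006).

\bibitem{DG} B. Dimler and F. Gaia, \emph{Special Lagrangians with multiple isolated singularities}, arXiv:2607.26302.

\bibitem{Donaldson} S. Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. \textbf{72} (2021).

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).

\bibitem{Haskins} M. Haskins, \emph{Special Lagrangian cones}, Amer. J. Math. \textbf{126} (2004).

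\bibitem{HK1} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007).

\bibitem{HK2} M. Haskins and N. Kapouleas, \emph{Gluing constructions of special Lagrangian cones}, Handbook of Geometric Analysis, No. 1, International Press, 2008.

\bibitem{HK3} M. Haskins and N. Kapouleas, \emph{Twisted products and $SO(p)\times SO(q)$-invariant special Lagrangian cones}, arXiv:1005.1419.

\bibitem{HP} M. Haskins and T. Pacini, \emph{Obstructions to special Lagrangian desingularizations and the Lagrangian prescribed boundary problem}, Geom. Topol. \textbf{10} (2006).

\bibitem{He} S. He, \emph{The branched deformations of the special Lagrangian submanifolds}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem{HOP} S. Heller, C. Ouyang and F. Pedit, \emph{Embedded special Legendrian surfaces in $\Sph^5$}, arXiv:2604.21521.

\bibitem{Hilden} H. Hilden, \emph{Every closed orientable 3-manifold is a 3-fold branched covering space of $S^3$}, Bull. Amer. Math. Soc. \textbf{80} (1974).

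\bibitem{Joyce} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. \textbf{63} (2003).

\bibitem{Kapouleas} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. \textbf{131} (1990).

\bibitem{Lawlor} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).

\bibitem{Montesinos} J. M. Montesinos, \emph{A representation of closed orientable 3-manifolds as 3-fold branched coverings of $S^3$}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem{Pacini} T. Pacini, \emph{Special Lagrangian conifolds, II: Gluing constructions in $\C^m$}, arXiv:1109.3339.

\bibitem{RT} J. Rauch and M. Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. \textbf{18} (1975).

\bibitem{SW} R. Schoen and J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001).

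\bibitem{Ye} G. Ye, \emph{Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.

\bibitem{Zworski} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
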